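\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\bQl}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bFl}{\overline{\mathbb{F}}_\ell}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
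\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Cen}{\mathrm{Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Genericity of unipotent blocks]{Genericity of unipotent blocks of finite reductive groups with abelian Sylow subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many invariants of a finite reductive group $G(q)$, at a prime $\ell\nmid q$, depend on $q$ only through the closed subgroup of $\Zl^\times$ that it generates. The genericity question asks whether the unipotent $\ell$-blocks themselves have this property, up to Morita equivalence. We prove that they do, in all types other than the Suzuki and Ree types, when $\ell$ is odd and very good, $\ell$ divides a single cyclotomic factor of the group order, and the two values of $q$ are equal or inverse modulo $\ell$. The last condition is automatic when $q$ has order $1$, $2$, $3$, $4$ or $6$ modulo $\ell$. The proof joins the two groups by a one-parameter family of algebras, and shows that the family is generically constant by means of a rigidity theorem for integral group algebras.
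\end{abstract}

\maketitle

{\small \setcounter{tocdepth}{1} \tableofcontents}

\section{Introduction: main results and open cases}

Lusztig showed that the unipotent characters of a finite reductive group $G(q)$ are parametrized independently of $q$. Brou\'e, Malle and Michel \cite{BMM} then showed that, for large $\ell$, their distribution into $\ell$-blocks depends only on the order of $q$ modulo $\ell$. This article is about the corresponding problem for the module categories of these blocks. The theorems are stated in \S\ref{ss:main}, and \S\ref{ss:restrictions} lists the cases that they leave open.

Two aspects of the argument deserve mention at the outset. First, we never determine the blocks that we compare. In particular, we use no decomposition numbers and no case of Brou\'e's abelian defect group conjecture. Second, we must work with $\ell$-adic coefficients even to obtain the result modulo $\ell$. The reason is that permutation modules have no self-extensions over $\Zl$, whereas over $\mathbb{F}_\ell$ they usually do.

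\subsection{Motivation}
Fix an irreducible root datum of adjoint type, with Weyl group $W$, and an automorphism $\sigma$ of it preserving a set of simple roots. For each prime power $q$, these data define a simple adjoint group $\bG$ with a Frobenius endomorphism $F$, and a finite group $G(q)=\bG^F$. Let $\ell\nmid q$ be an odd prime. We write $B(q)$ for the sum of the unipotent blocks of $\Zl G(q)$, and $\cO$ for the ring of Witt vectors of $\bFl$.

Let $d$ be the order of $q$ modulo $\ell$, and let $N$ be the largest power of $\ell$ dividing $q^d-1$. Knowing the pair $(d,N)$ is the same as knowing the closed subgroup $\overline{\langle q\rangle}\subseteq\Zl^\times$.

\subsubsection{The genericity question}
The $\ell$-completed classifying space of $G(q)$ depends only on $\overline{\langle q\rangle}$, by work of Friedlander \cite{Fr} and of Broto, M\o ller and Oliver \cite{BMO}. Hence so does the thick subcategory of the derived category generated by the trivial module. This is much less than the principal block. For instance, a group with an abelian Sylow subgroup has the same completed classifying space as the Sylow normalizer, but the two principal blocks are seldom Morita equivalent. One is led to the following question; see Rouquier's discussion in \cite[\S 6.1]{Ro2}.

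\begin{question}\label{q:generic}
Suppose that $\overline{\langle q\rangle}=\overline{\langle q'\rangle}$. Are $\cO\otimes B(q)$ and $\cO\otimes B(q')$ Morita equivalent?
\end{question}

Here $q$ and $q'$ may be powers of different primes.

\subsubsection{Earlier results}
When $d=1$ and $\ell\nmid|W|$, Puig \cite{Pu} identified the principal block, up to Morita equivalence, with that of the normalizer of a split torus. Unipotent blocks with cyclic defect groups are described by their Brauer trees, whose determination was completed by Craven, Dudas and Rouquier \cite{CDR}. For general linear groups, Chuang and Rouquier \cite{CR} determined the blocks with abelian defect groups up to derived equivalence.

The closest work to ours is that of Eteve \cite{E3}, which applies to all types. He proves that for every $q$ there exists an integer $n_q$ such that $\mathbb{F}_\ell\otimes B(q)$ and $\mathbb{F}_\ell\otimes B(q')$ are Morita equivalent whenever $q'\equiv q \bmod \ell^{n_q}$. He also proves that, for $\ell$ large enough in terms of the type, the unipotent decomposition matrix depends only on $q$ modulo $\ell$.

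\subsubsection{The subject of this paper}
Eteve describes $B(q)$ in terms of Soergel bimodules, in such a way that $q$ may be replaced by any $\ell$-adic unit. His parameter space $\Zl^\times$ is totally disconnected, so continuity compares only nearby values of $q$. Question \ref{q:generic} also involves values which are not close. We reach these by passing through algebras that correspond to no value of $q$.

\subsection{Genericity in the abelian case: main theorems}\label{ss:main}
We impose the following hypothesis, which depends only on $\ell$, $d$ and the type.
\begin{enumerate}
\item[(A)] The prime $\ell$ is odd and very good, and none of the cyclotomic polynomials $\Phi_{d\ell^i}$, $i\geq 1$, divides the order polynomial of $G$.
\end{enumerate}
For odd $\ell$, very good means that $\ell\nmid n$ in type $A_{n-1}$, that $\ell\geq5$ in types $G_2,F_4,E_6,E_7$, and that $\ell\geq7$ in type $E_8$. Hypothesis (A) holds whenever $\ell\nmid|W|$. It implies that the Sylow $\ell$-subgroups of $G(q)$ are abelian.

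\subsubsection{Statements}

\begin{theorem}\label{t:main}
Assume \textup{(A)}. Suppose that $\overline{\langle q\rangle}=\overline{\langle q'\rangle}$ and that $q'\equiv q^{\pm1}\bmod\ell$. Then there is an $\cO$-linear Morita equivalence between $\cO\otimes B(q)$ and $\cO\otimes B(q')$, under which unipotent characters correspond to unipotent characters.
\end{theorem}

In particular, the two unipotent decomposition matrices agree up to the order of the rows and columns. If $d\in\{1,2,3,4,6\}$, any two elements of order $d$ in $\mathbb{F}_\ell^\times$ are equal or inverse. This gives:

\begin{corollary}\label{c:small}
Under \textup{(A)}, Question \ref{q:generic} has a positive answer for $d\in\{1,2,3,4,6\}$.
\end{corollary}

For the exceptional groups, these values of $d$ account for nearly all the non-cyclic Sylow subgroups.

\begin{corollary}\label{c:exceptional}
Let $G$ be of type $G_2$, ${}^3D_4$, $F_4$, $E_6$, ${}^2E_6$, $E_7$ or $E_8$, and let $\ell\geq5$ be a good prime for which the Sylow $\ell$-subgroups of $G(q)$ are not cyclic. Then Question \ref{q:generic} has a positive answer, except possibly in the following cases:
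\begin{enumerate}
\item[(i)] $\ell\in\{5,7\}$ divides $|W|$, and $d\leq2$;
\item[(ii)] $G$ is of type $E_8$, $d\in\{5,8,10,12\}$, and $q'\not\equiv q^{\pm1}\bmod\ell$.
\end{enumerate}
\end{corollary}

Indeed, inspection of the order polynomials shows that (A) holds outside case (i). It also shows that $\Phi_d^2$ divides the order polynomial only if $d\in\{1,2,3,4,6\}$, or if $G$ and $d$ are as in (ii).

\begin{example}
Let $\ell=7$. Each of $q=2,4,9,11$ has $(d,N)=(3,7)$. So the sums of the unipotent $7$-blocks of $E_8(2)$, $E_8(4)$, $E_8(9)$ and $E_8(11)$ are Morita equivalent over $\cO$. The Sylow subgroups have order $7^4$.
\end{example}

\subsubsection{Rigidity of integral group algebras}
The proof rests on a statement about arbitrary finite groups. Let $\Gamma$ be a finite group and $B$ a sum of blocks of $\Zl\Gamma$. A \emph{deformation} of $B$ is an algebra $\hB$, finite and free over $\hA:=\Zl[[u]]$, together with an identification $\hB/u=B$. It is \emph{trivial} if this identification lifts to an isomorphism $\hB\cong B[[u]]$.

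By the \emph{stable category} of an algebra we mean the quotient of its bounded derived category of finitely generated modules by the perfect complexes.

\begin{definition}\label{d:lifts}
A subgroup $C\leq\Gamma$ \emph{lifts stably} to $\hB$ if there is a bounded complex of finitely generated $(\hB,\Zl C)$-bimodules whose derived reduction modulo $u$ is isomorphic to a shift of $B$ in the stable category of $(B,\Zl C)$-bimodules.
\end{definition}

\begin{theorem}\label{t:rigid}
Let $\hB$ be a deformation of $B$. Suppose that, for every $g\in\Gamma$, some Sylow $\ell$-subgroup of $C_\Gamma(g)$ is generated by subgroups which lift stably to $\hB$. Then $\hB$ is trivial.
\end{theorem}

\subsubsection{Outline of the proof}
The algebra $B(q)$ is recovered from the category of Soergel bimodules over a power series ring $R$, together with an automorphism $\psi$ of $R$ which depends on $q$. The construction makes sense for other automorphisms of $R$. We choose coordinates in which $W$ acts linearly, and join the automorphisms for $q$ and $q'$ by a straight line. This gives a family of algebras over a line (\S\ref{s:soergel}).

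Deligne--Lusztig induction deforms along with this family. For suitable cyclic subgroups $C$, the complex defining it is stably isomorphic to the group algebra (\S\ref{s:extremal}). So these subgroups lift stably, and Theorem \ref{t:rigid} shows that the family is formally trivial at both endpoints. Each endpoint is therefore isomorphic to the general fibre (\S\ref{s:rigidity}).

\subsection{Restrictions on the prime, the group, and the equivalence}\label{ss:restrictions}
We do not answer Question \ref{q:generic} in full. We prove nothing when (A) fails, and in particular nothing for non-abelian Sylow subgroups. When (A) holds and $d\notin\{1,2,3,4,6\}$, Theorem \ref{t:main} leaves at most $\varphi(d)/2$ Morita classes for each pair $(d,N)$, and we do not show that they coincide. Our equivalences are not explicit, and we do not claim that they preserve source algebras.

The link between finite groups and Soergel bimodules is quoted in Theorem \ref{t:trace}. It comes from the preprints \cite{E1,E2,E3}, and \cite{E3} excludes the Suzuki and Ree groups.

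\section{Extremal cyclic subgroups}\label{s:extremal}

\subsection{Conventions}
Hypothesis (A) is in force from now on, except in \S\ref{ss:recollections} and \S\ref{ss:rigid}. For an abelian finite group $H$, we write $H_\ell$ for its Sylow $\ell$-subgroup. We write $\Cen(-)$ for the centre of a group or an algebra.

The prime $\ell$ divides $\Phi_e(q)$ only if $e=d\ell^i$ with $i\geq0$. By (A), a Sylow $\Phi_d$-torus \cite{BM} thus contains a Sylow $\ell$-subgroup of $\bG^F$, and so all $\ell$-subgroups of $\bG^F$ are abelian. Since $\ell$ is very good, the centralizer in $\bG$ of such a subgroup is an $F$-stable Levi subgroup; see \cite{St2} and \cite[Proposition 13.16]{CE}. Since $\bG$ is adjoint, the centre of every Levi subgroup is a torus.

\subsection{Tori and centralizers}

\begin{lemma}\label{l:tori}
For every $F$-stable torus $\bT\subseteq\bG$, the group $\bT^F_\ell$ is a free $\Z/N$-module.
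\end{lemma}

\begin{proof}
Let $M$ be the cocharacter lattice of $\bT$, tensored with $\Zl$. Then $\bT^F_\ell\cong M/(q\tau-1)M$, where $\tau$ has finite order and its characteristic polynomial divides the order polynomial of $G$. Write $M=M'\oplus M''$, with $q\tau-1$ topologically nilpotent on $M'$ and invertible on $M''$.

The eigenvalues of $\tau$ on $M'$ are roots of unity congruent to $q^{-1}$, so their orders have the form $d\ell^i$. By (A), $i=0$. Hence $\tau$ acts on $M'$ by the scalar $\zeta^{-1}$, where $\zeta\in\Zl^\times$ is the Teichm\"uller lift of $q$. Finally, $q\zeta^{-1}-1$ generates $N\Zl$.
\end{proof}

\begin{definition}
A cyclic subgroup $C\leq\bG^F$ of order $N$ is \emph{extremal} if all of its nontrivial elements have the same centralizer in $\bG$.
\end{definition}

\begin{proposition}\label{p:generate}
For every $g\in\bG^F$, each Sylow $\ell$-subgroup of $C_{\bG^F}(g)$ is a direct product of extremal subgroups.
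\end{proposition}

\begin{proof}
Let $P$ be such a Sylow subgroup, and let $\bM=C_\bG(P)$. Then $g\in\bM$, so $P\subseteq\Cen(\bM)^F_\ell\subseteq C_{\bG^F}(g)$. It follows that $P=\Cen(\bM)^F_\ell$. By Lemma \ref{l:tori}, $P\cong(\Z/N)^m$ for some $m\geq0$.

Let $\Omega$ be the $\ell$-torsion subgroup of $P$, and choose a maximal torus of $\bM$. Since $\bG$ is adjoint, its roots separate the points of this torus. So there are roots $\alpha_1,\dots,\alpha_m$ whose restrictions form a basis of $\Hom(\Omega,\mu_\ell)$. Choose a basis $z_1,\dots,z_m$ of $\Omega$ with $\alpha_j(z_i)=1$ for $j\neq i$, and put
\[
\bL_i=C_\bG(z_i),\qquad C_i=\Cen(\bL_i)^F_\ell .
\]
We have $C_i\subseteq P$, because $\bL_i\supseteq\bM$. For $j\neq i$, the root $\alpha_j$ is a root of $\bL_i$, and so it is trivial on $C_i$. Thus $C_i\cap\Omega=\langle z_i\rangle$. By Lemma \ref{l:tori}, $C_i$ is cyclic of order $N$, and therefore $P=C_1\times\dots\times C_m$.

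Finally, if $1\neq z\in C_i$, then $z_i$ is a power of $z$. Hence $\bL_i\subseteq C_\bG(z)\subseteq C_\bG(z_i)=\bL_i$.
\end{proof}

\subsection{Stabilizers on Deligne--Lusztig varieties}
Let $\bL$ be an $F$-stable Levi complement in a parabolic subgroup with unipotent radical $\bU$. The variety
\[
\bX_\bU=\{g\bU\in\bG/\bU \mid g^{-1}F(g)\in\bU\cdot F(\bU)\}
\]
has commuting actions of $\bG^F$ on the left and of $\bL^F$ on the right. Let $e\in\Zl\bG^F$ and $e_L\in\Zl\bL^F$ be the central idempotents which cut out the sums $B=B(q)$ and $B_L$ of unipotent blocks. Deligne--Lusztig induction respects rational series \cite[Th\'eor\`eme 11.4]{BR}, so that
\begin{equation}\label{e:series}
X_L:=\RG_c(\bX_\bU,\Zl)\,e_L\cong e\,\RG_c(\bX_\bU,\Zl).
\end{equation}

The next proposition is a fixed point computation of the kind used by Rouquier \cite{Ro1} and by Bonnaf\'e, Dat and Rouquier \cite{BDR}.

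\begin{proposition}\label{p:stable}
Let $C$ be extremal and let $\bL=C_\bG(C)$. Then $X_L\cong B$ in the stable category of $(B,\Zl C)$-bimodules.
\end{proposition}

\begin{proof}
Let $\bX_0\subseteq\bX_\bU$ be the image of $\bG^F$. It is a finite set, stable under $\bG^F\times C$. We claim that every point outside $\bX_0$ has a stabilizer of order prime to $\ell$.

Suppose that $(h,z)\in\bG^F\times C$ has order $\ell$ and fixes $g\bU\in\bX_\bU$. This means that $g^{-1}hg\in z\bU$. As $\bU$ has no element of order $\ell$, we have $z\neq1$. So $C_\bG(z)=\bL$, and $z\bU$ is a single $\bU$-conjugacy class. We may therefore choose $g$ in its coset so that $g^{-1}hg=z$. Applying $F$ shows that $g^{-1}F(g)$ centralizes $z$. Hence
\[
g^{-1}F(g)\in\bL\cap\bU\cdot F(\bU)=\{1\},
\]
where the equality holds because $\bL\bU\cap F(\bU)\subseteq\bU$. Thus $g\in\bG^F$, which proves the claim.

It follows that $\RG_c(\bX_\bU\setminus\bX_0,\Zl)$ is perfect over $\Zl[\bG^F\times C]$; see \cite[\S 3]{DL} and \cite{Ri}. So $\RG_c(\bX_\bU,\Zl)$ is stably isomorphic to $\Zl[\bX_0]=\Zl[\bG^F/U_0]$, where $U_0=\bG^F\cap\bU$.

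Let $\delta C\leq\bG^F\times C$ be the diagonal copy of $C$. The kernel of $\Zl\bG^F\to\Zl[\bG^F/U_0]$ is induced from the augmentation ideal of $\Zl U_0$, viewed as a module for $U_0\rtimes\delta C$. This ideal has the basis $\{v-1\mid 1\neq v\in U_0\}$, which the Sylow subgroup $\delta C$ permutes freely. So the kernel is projective. Multiplying by $e$ and using \eqref{e:series} completes the proof.
\end{proof}

\section{Unipotent blocks via Soergel bimodules}\label{s:soergel}

Our conventions on categorical traces, and their formal properties (T1)--(T5), are collected in Appendix \ref{s:traces}.

\subsection{Recollections on the Hecke category}\label{ss:recollections}
In this subsection, $\bG$ may be any connected reductive group over $\mathbb{F}_q$ with connected centre. Let $Y$ be its cocharacter lattice, of rank $r$, and let $S$ be the set of simple roots. Frobenius acts on $Y$ by $q\sigma$, with $\sigma$ of finite order.

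\subsubsection{Soergel bimodules}
Let $R$ be the completion of the group algebra $\Zl[Y]$ at its augmentation ideal, and write $e^\lambda\in R$ for the image of $\lambda\in Y$. Let $\psi$ be the automorphism of $R$ given by
\[
\psi(e^\lambda)=e^{q\sigma(\lambda)}.
\]
For $I\subseteq S$, put $Q_I=R^{W_I}$, and put $Q=Q_S$. By the Pittie--Steinberg theorem \cite{St1}, each $Q_I$ is a power series ring in $r$ variables over $\Zl$, and $R$ is finite and free over it.

Let $\sS$ be the category of $R$-bimodules generated by the $R\otimes_{R^s}R$, for simple reflections $s$, under tensor products, sums and summands. It is a rigid $Q$-linear monoidal category whose Hom modules are finitely generated over $Q$. Let $\BB$ be the sum of all tensor products of at most $n_0$ of the generators, where $n_0$ is the number of positive roots. Every indecomposable object of $\sS$ is a summand of $\BB$. The \emph{Hecke category} is $\sH=\operatorname{Ind}\mathrm{Ch}^b(\sS)$; see \cite{BeR,E3}. Transport of structure along $\psi$ is a monoidal autoequivalence of $\sH$.

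\subsubsection{Levi subgroups}\label{sss:levi}
Using only the reflections in $I$, we define $\sS_I$, $\BB_I$ and $\sH_I$ in the same way. Every $F$-stable Levi subgroup $\bL$ is described by a pair $(I,w)$ with $w\in W$ and $w\sigma(I)=I$. The Hecke category of $\bL$ is $\sH_I$, and the associated automorphism of $R$ is $w\psi$.

Let $\Delta_w\in\sH$ be the standard object (Rouquier complex) attached to $w$. It is invertible, and conjugation by it restricts to the monoidal functor $\sS_{\sigma(I)}\to\sS_I$ of transport along $w$. Thus
\begin{equation}\label{e:bimod}
(\sH_I)_w\longrightarrow\sH,\qquad X\longmapsto X\otimes\Delta_w,
\end{equation}
is a $Q$-linear functor of $(\sH_I,\sH_{\sigma(I)})$-bimodules. It does not involve $q$. Twisting the right actions by $\psi$ and applying (T3), we obtain
\begin{equation}\label{e:ind}
\Tr_{\Zl}(\sH_I,w\psi)\longrightarrow\Tr_{\Zl}(\sH,\psi).
\end{equation}

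\subsubsection{The trace of Frobenius}
The description of representations of $\bG^F$ as a categorical trace is due to Eteve \cite{E1}, Zhu \cite{Zh}, and Gaitsgory, Rozenblyum and Varshavsky \cite{GRV}. We use it in the form given in \cite[\S 1.1]{E3}, which also contains the comparison with Deligne--Lusztig induction. For part (i), see \cite{E2}.

\begin{theorem}[\cite{E1,E2,E3}]\label{t:trace}
Let $B$ be the sum of the unipotent blocks of $\Zl\bG^F$. There is a $\Zl$-linear equivalence $\Tr_{\Zl}(\sH,\psi)\simeq D(B)$ with the following properties.
\begin{enumerate}
\item[(i)] It takes $\tr(\BB)$ to a finitely generated projective generator.
\item[(ii)] Up to a shift, it identifies \eqref{e:ind} with the Deligne--Lusztig induction functor $X_L\otimes^{\mathrm L}_{B_L}-$, for the parabolic subgroup determined by $(I,w)$.
\item[(iii)] If $\bG$ is a torus, then $e^\lambda$ acts through the image of $\lambda$ under the usual surjection $Y\to\bG^F_\ell$ of \cite[\S 5]{DL}.
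\end{enumerate}
\end{theorem}

By (T4), the ring $Q$ maps to the centre of $B$.

\begin{lemma}\label{l:central}
\begin{enumerate}
\item[(i)] An irreducible character of $B$ is unipotent if and only if $Q$ acts on it through the augmentation.
\item[(ii)] For every $x\in\Cen(\bG)^F_\ell$, there is $\lambda\in Y^W$ such that $e^\lambda\in Q$ and $x$ have the same image in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every irreducible character of $B$ occurs in the cohomology of $X_T\otimes\bQl$ for some $F$-stable maximal torus $\bT$ \cite[Corollary 7.7]{DL}. By Theorem \ref{t:trace}, $Q$ acts there through $Q\subseteq R\to\Zl\bT^F_\ell$. On the isotypic part for a character $\theta$ of $\bT^F_\ell$, this is the augmentation exactly when $\theta=1$. This proves (i).

For (ii), note that $Y^W$ is the cocharacter lattice of the torus $\Cen(\bG)$, and take $\lambda\in Y^W$ mapping to $x$. Then $e^\lambda$ and $x$ act in the same way on the cohomology of every $X_T$. So they agree on every irreducible character of $B$.
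\end{proof}

\subsection{Rings of fixed points}
We return to the adjoint group $\bG$ and to hypothesis (A). Define an ideal of $R$ by
\[
J=(e^{N\lambda}-1\mid\lambda\in Y).
\]
For a pair $(I,w)$ as in \S\ref{sss:levi}, let $\fb_{I,w}\subseteq Q_I$ be the ideal generated by all $w\psi(f)-f$ with $f\in Q_I$. Put $\fb=\fb_{S,1}$ and $Z=Q/\fb$.

\begin{lemma}\label{l:fixed}
The ideal $\fb_{I,w}$ is generated by the regular sequence $(w\psi(y_i)-y_i)$, where $y_1,\dots,y_r$ are coordinates on $Q_I$. The quotient $Q_I/\fb_{I,w}$ is reduced, and is finite and free over $\Zl$. Moreover,
\[
J\cap Q_I\subseteq\fb_{I,w}.
\]
\end{lemma}

The last inclusion is where Lemma \ref{l:tori} enters. The proof is given in \S\ref{ss:fixed}.

The automorphisms $w\psi$ act trivially on $Z$. The next lemma, proved in \S\ref{ss:relative}, lets us take traces over this finite ring.

\begin{lemma}\label{l:relative}
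There are equivalences $\Tr_{\Zl}(\sH_I,w\psi)\simeq\Tr_Z(\sH_I\otimes_QZ,w\psi)$, compatible with the functors $\tr$ and with \eqref{e:ind}.
\end{lemma}

\subsection{Admissible families}
Let $A$ be the $\ell$-adic completion of $\Zl[u]$. Let $R_A$ be the ring of series $\sum f_iu^i$ in which $f_i\in R$ tends to $0$ for the topology of the maximal ideal. Define $Q_A$ and $Z_A=Z\otimes A$ in the same way. Then $Q_A$ is flat over $Q$, and $R_A=R\otimes_QQ_A$. Invariance under a subgroup of $W$, and membership in an ideal extended from $R$ or $Q_I$, can be tested coefficient by coefficient.

\begin{definition}
An \emph{admissible family through $\psi$} is a continuous $A$-algebra automorphism $\Psi$ of $R_A$ such that:
\begin{enumerate}
\item[(a)] $\Psi v\Psi^{-1}=\sigma v\sigma^{-1}$ for all $v\in W$;
\item[(b)] $\Psi(f)\equiv\psi(f)\bmod JR_A$ for all $f\in R_A$;
\item[(c)] $\Psi$ specializes to $\psi$ at $u=0$.
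\end{enumerate}
\end{definition}

Fix such a family. By flat base change, $\sH\otimes_QQ_A$ is the Hecke category built from the bimodules $R_A\otimes_{R_A^s}R_A$. By (a), transport along $\Psi$ permutes these bimodules, and so it is a monoidal autoequivalence.

For $f\in Q_A$, the coefficients of $\Psi(f)-\psi(f)$ lie in $J\cap Q\subseteq\fb$. Hence $\Psi$ induces the identity of $Z_A$. We may therefore define
\[
\sT_L=\Tr_{Z_A}(\sH_I\otimes_QZ_A,\,w\Psi)
\]
for each Levi subgroup $\bL$ given by a pair $(I,w)$. For $\bL=\bG$ we omit the subscript, and we put
\[
E(\Psi)=H^0\REnd_{\sT}(\tr\BB).
\]

By (T2), the complex $\REnd_{\sT_L}(\tr\BB_I)$ is represented by finite free $A$-modules in degrees $\leq0$. In particular, $E(\Psi)$ is a finite $Z_A$-algebra whose formation commutes with base change in $A$. By Theorem \ref{t:trace}(i) and Lemma \ref{l:relative}, its fibre at $u=0$ is the endomorphism ring of a projective generator for $B$.

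\begin{proposition}\label{p:family}
\begin{enumerate}
\item[(i)] For each $\bL$, there is a deformation $\hB_L$ of $B_L$ such that $\sT_L\otimes_A\hA\simeq D(\hB_L)$, with $\tr\BB_I$ corresponding to a projective generator.
\item[(ii)] There is a bounded complex of finitely generated $(\hB,\hB_L)$-bimodules whose derived reduction modulo $u$ is $X_L$.
\item[(iii)] For every $x\in\Cen(\bL)^F_\ell$, the element $xe_L$ lifts to an element $\hat x\in\hB_L$ with $\hat x^N=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The complex $\REnd(\tr\BB_I)\otimes_A\hA$ is a bounded above complex of finite free modules over the local ring $\hA$. By Theorem \ref{t:trace}(i), applied to $\bL$, its reduction modulo $u$ is a free $\Zl$-module in degree $0$. So its minimal model is a free $\hA$-module in degree $0$.

By (T2), $\sT_L\otimes_A\hA$ is thus the derived category of a finite free $\hA$-algebra whose reduction is Morita equivalent to $B_L$. Lift the projective module corresponding to $B_L$, and let $\hB_L$ be the opposite of its endomorphism ring.

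(ii) Extend scalars in \eqref{e:bimod} to $Z_A$, and twist the right actions by $\Psi$. By (T3) we obtain an $A$-linear functor $\sT_L\to\sT$, which preserves colimits and compact objects and specializes to \eqref{e:ind}. Over $\hA$, it is given by a complex of $(\hB,\hB_L)$-bimodules which is perfect over $\hB$. By Theorem \ref{t:trace}(ii), a shift of this complex reduces to $X_L$.

(iii) Let $\mathfrak c\subseteq Q_I[[u]]$ be the ideal generated by the elements $w\Psi(f)-f$, for $f\in Q_I$. By (T4), the map $Q_I\to\Cen(B_L)$ lifts to a map $Q_I[[u]]/\mathfrak c\to\Cen(\hB_L)$.

For $f\in Q_I$, the series $w\Psi(f)-w\psi(f)$ has no constant term, by (c). Its coefficients lie in $J\cap Q_I$, by (a) and (b). Lemma \ref{l:fixed} therefore gives
\[
w\Psi(f)-f\equiv w\psi(f)-f\mod u\,\fb_{I,w}[[u]].
\]
By Nakayama's lemma, $\mathfrak c=\fb_{I,w}[[u]]$.

By Lemma \ref{l:central}(ii), applied to $\bL$, there is $\lambda\in Y^{W_I}$ such that $e^\lambda$ maps to $xe_L$. Let $\hat x$ be the image of $e^\lambda$ in $\hB_L$. Then $\hat x^N=1$, since $e^{N\lambda}-1\in J\cap Q_I\subseteq\mathfrak c$.
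\end{proof}

To construct admissible families, we need linear coordinates on $R$. Let $\mathfrak a\subset R$ be the augmentation ideal.

\begin{lemma}\label{l:linear}
There is a $W$-stable $\Zl$-submodule $V\subset\mathfrak a$ which maps isomorphically onto $\mathfrak a/\mathfrak a^2$.
\end{lemma}

If $\ell\nmid|W|$, this follows by averaging. For the general case, see \S\ref{ss:linear}.

\section{Rigidity and main results}\label{s:rigidity}

\subsection{Proof of Theorem \ref{t:rigid}}\label{ss:rigid}
We use Gerstenhaber's description of deformations by Hochschild cocycles \cite{Ge}. Let $n\geq1$, and suppose that $\hB$ has been identified with $B[[u]]$ as an $\hA$-module in such a way that its product satisfies
\begin{equation}\label{e:kappa}
a*b\equiv ab+u^n\kappa(a,b)\mod u^{n+1},\qquad a,b\in B.
\end{equation}
Then $\kappa$ is a Hochschild cocycle. If it is a coboundary, we may change the identification by a map congruent to the identity modulo $u^n$, so that \eqref{e:kappa} holds with $n+1$ in place of $n$. These changes converge. So it suffices to prove that the class
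\[
[\kappa]\in\HH^2(B)=H^2(\Gamma,B)
\]
vanishes, where $\Gamma$ acts on $B$ by conjugation. We do this in three steps. In the first two, $C$ is a subgroup which lifts stably. We put $\Lambda=B\otimes\Zl C$ and $\widehat\Lambda=\hB\otimes\Zl C$, and regard bimodules as left modules over these algebras.

\medskip
\underline{Step I: passage to a rigid lattice.}
Represent the complex of Definition \ref{d:lifts} by a bounded above complex $P^\bullet$ of finitely generated projective $\widehat\Lambda$-modules. For $j\ll0$, let $\widehat M$ be the cokernel of $P^{j-1}\to P^j$. It is a second syzygy over the two-dimensional regular local ring $\hA$, so it is free over $\hA$. Hence $P^{\leq j}/u$ is a resolution of the lattice $M=\widehat M/u$. It follows that $M$ is stably isomorphic to a shift of $B$.

The order $\Lambda$ is symmetric. So the groups $\Ext^i_\Lambda$ between lattices, for $i\geq1$, can be computed in the stable category. We obtain isomorphisms
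\begin{equation}\label{e:ext}
\Ext^i_\Lambda(M,M)\cong\Ext^i_\Lambda(B,B),\qquad i\geq1.
\end{equation}
For $i=2$ these match the two images of any class in $\HH^2(\Lambda)$. This is because such a class defines a natural transformation $\mathrm{id}\to[2]$ which commutes with the shift.

The group $\Ext^1_\Lambda(B,B)$ is a summand of $H^1(\Gamma\times C,\End_{\Zl}(\Zl\Gamma))$. The coefficients here form a permutation module, and $H^1(H,\Zl)=0$ for every finite group $H$. So $\Ext^1_\Lambda(M,M)=0$.

\medskip
\underline{Step II: the restriction of $[\kappa]$ to $C$ vanishes.}
By \eqref{e:kappa}, $\widehat\Lambda/u^n=\Lambda[u]/u^n$. Since $\Ext^1_\Lambda(M,M)=0$, the module $\widehat M/u^n$ is isomorphic to $M[u]/u^n$. We may therefore identify $\widehat M$ with $M[[u]]$ so that the action satisfies
\[
a*m\equiv am+u^n\eta(a,m)\mod u^{n+1},\qquad a\in\Lambda,\ m\in M.
\]
Extend $\kappa$ to $\Lambda$ using the multiplication of $\Zl C$. Associativity of the action gives
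\[
\kappa(a,b)m=a\eta(b,m)-\eta(ab,m)+\eta(a,bm).
\]
So $[\kappa]$ maps to zero in $\HH^2(\Lambda,\End_{\Zl}M)=\Ext^2_\Lambda(M,M)$. By \eqref{e:ext}, it maps to zero in
\[
\Ext^2_\Lambda(B,B)=H^2(\Gamma\times C,\End_{\Zl}B).
\]
This last image is obtained from $[\kappa]\in H^2(\Gamma,B)$ by inflation, followed by the left multiplication map $B\to\End_{\Zl}B$. Restrict it to the diagonal copy of $C$, and evaluate endomorphisms at the identity of $B$. The result is the restriction of $[\kappa]$ to $H^2(C,B)$, which is therefore zero.

\medskip
\underline{Step III: detection.}
The $\Gamma$-module $B$ is a summand of $\Zl\Gamma$. By Shapiro's lemma,
\[
H^2(\Gamma,\Zl\Gamma)=\bigoplus_gH^2(C_\Gamma(g),\Zl)=\bigoplus_g\Hom(C_\Gamma(g),\Ql/\Zl),
\]
where $g$ runs over representatives of the conjugacy classes. The component $\kappa_g$ of $[\kappa]$ is obtained by restricting to $C_\Gamma(g)$ and taking the coefficient of $g$.

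By Step II, the homomorphism $\kappa_g$ vanishes on each subgroup of $C_\Gamma(g)$ which lifts stably. By hypothesis it then vanishes on a Sylow $\ell$-subgroup. Its image is an $\ell$-group, so $\kappa_g=0$. Hence $[\kappa]=0$. \qed

\subsection{Admissible families are generically constant}
Let $\Psi$ be an admissible family through $\psi$. Write $E=E(\Psi)$, and let $E_0$ be its fibre at $u=0$.

\begin{proposition}\label{p:formal}
There is an isomorphism of $Z[[u]]$-algebras $E\otimes_A\hA\cong E_0[[u]]$.
\end{proposition}

\begin{proof}
Let $C$ be extremal, and put $\bL=C_\bG(C)$. Then $C$ is a cyclic subgroup of order $N$ in $\Cen(\bL)^F$. By Proposition \ref{p:family}(iii), the map $\Zl C\to B_L$ lifts to $\hB_L$. Restrict the complex of Proposition \ref{p:family}(ii) along this lift. Its reduction is stably isomorphic to $B$, by Proposition \ref{p:stable}. So $C$ lifts stably to $\hB$.

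Proposition \ref{p:generate} and Theorem \ref{t:rigid} now show that $\hB\cong B[[u]]$. The algebra $E\otimes_A\hA$ is the endomorphism ring of a projective $\hB$-module, and every finitely generated projective $B[[u]]$-module is extended from $B$. This gives an isomorphism of $\hA$-algebras $E\otimes_A\hA\cong E_0[[u]]$ which reduces to the identity.

Under this isomorphism, the structure map becomes a homomorphism $Z\to\Cen(E_0)[[u]]$ lifting the given one. By Lemma \ref{l:fixed}, $Z\otimes\Ql$ is \'etale over $\Ql$. As $E_0$ is torsion-free, the only such lift is the constant one.
\end{proof}

For $c\in\cO$, write $E_c$ for the $\cO$-algebra obtained from $E$ by specializing $u$ to $c$.

\begin{corollary}\label{c:generic}
Let $m\geq1$. For all $c\in\cO$ outside finitely many residue classes modulo $\ell$, there is an isomorphism of $(Z\otimes\cO)$-algebras $E_c/\ell^m\cong E_0\otimes\cO/\ell^m$.
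\end{corollary}

\begin{proof}
The algebra $E/\ell^m$ is finite over $A/\ell^m=(\Z/\ell^m)[u]$. By Proposition \ref{p:formal}, it is free over an affine open neighbourhood $U$ of the point $(\ell,u)$. The isomorphisms of $Z$-algebras between $E/\ell^m$ and the constant family with fibre $E_0/\ell^m$ form an affine scheme of finite type over $U$.

By the same proposition, this scheme has a section over the completed local ring. By Artin approximation \cite[Corollary 2.1]{Ar}, it has a section over an \'etale neighbourhood $U'\to U$. The image of $U'$ is a nonempty open subset of the affine line, so it omits only finitely many $\bFl$-points. If the residue of $c$ is not one of these, then the point $c\colon\operatorname{Spec}\cO/\ell^m\to U$ lifts to $U'$, because $\cO/\ell^m$ is strictly henselian.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Choose $\epsilon=\pm1$ such that $q'\equiv q^\epsilon\bmod\ell$. The diagram automorphisms $\sigma$ and $\sigma^{-1}$ are conjugate, so we may define $G(q')$ using $\sigma^\epsilon$. Let $\psi'$ be the corresponding automorphism of $R$, and put $\psi_1=(\psi')^\epsilon$. Then
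\[
\psi_1(e^\lambda)=e^{t\sigma(\lambda)},\qquad t=(q')^\epsilon\in\Zl^\times .
\]
The units $q$ and $t$ have the same Teichm\"uller lift, and each is congruent to it modulo $N$. So $\psi_1\equiv\psi\bmod J$. By Lemma \ref{l:fixed}, the ideals $\fb$ attached to $\psi$ and to $\psi'$ both contain $J\cap Q$. They are therefore equal, and the two groups have the same ring $Z$.

By Lemma \ref{l:linear}, $R_A$ is the ring of formal power series over $A$ on a basis of $V$. Define a continuous $A$-algebra endomorphism $\Psi$ of $R_A$ by
\[
\Psi(v)=(1-u)\psi(v)+u\psi_1(v),\qquad v\in V.
\]
Its linear part is $(q+u(t-q))\sigma$. This is invertible over $A$ because $\ell\mid t-q$, so $\Psi$ is an automorphism. Since $V$ is $W$-stable, conditions (a)--(c) can be checked on $V$, where they are clear. Thus $\Psi$ is an admissible family through $\psi$. Likewise, after the change of variable $u\mapsto1-u$, the automorphism $\Psi^\epsilon$ is an admissible family through $\psi'$.

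Exchanging the left and right actions on bimodules gives a $Q$-linear monoidal equivalence $\sH\simeq\sH^{\mathrm{rev}}$. It preserves $\BB$ and commutes with transport of structure. So $E(\Psi^{-1})\cong E(\Psi)$ as $Z_A$-algebras, by (T5).

Let $E_0$ and $E_1$ be the fibres of $E(\Psi)$ at $u=0$ and $u=1$. For either sign $\epsilon$, they are the endomorphism rings of projective generators for $B(q)$ and $B(q')$, and Corollary \ref{c:generic} applies at both points. Given $m$, choose $c\in\cO$ outside both finite sets of excluded residue classes. Then
\[
E_0\otimes\cO/\ell^m\cong E_c/\ell^m\cong E_1\otimes\cO/\ell^m .
\]

The isomorphisms of $Z$-algebras from $E_0$ to $E_1$ form an affine $\Zl$-scheme of finite type. We have shown that it has a point over $\cO/\ell^m$ for every $m$. By Greenberg's theorem \cite{Gr}, it has a point over $\cO$. This gives a $(Z\otimes\cO)$-linear Morita equivalence between $\cO\otimes B(q)$ and $\cO\otimes B(q')$. It matches the unipotent characters by Lemma \ref{l:central}(i). \qed

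\appendix

\section{Postponed proofs}

\subsection{Proof of Lemma \ref{l:fixed}}\label{ss:fixed}
Write $\phi=w\psi$. Since $\phi$ is continuous, the $r$ elements $\phi(y_i)-y_i$ generate $\fb_{I,w}$.

Let $\theta$ be a homomorphism from $R$ to an algebraically closed field which kills $\fb_{I,w}$. Then $\theta\phi$ and $\theta$ agree on $Q_I$, so $\theta\phi=\theta v$ for some $v\in W_I$. Put $\phi'=\phi v^{-1}$. Thus $\theta\phi'=\theta$, and $\phi'$ agrees with $\phi$ on $Q_I$.

The automorphism $\phi'$ is induced by $q\tau$ for some $\tau\in W\sigma$. So $\theta$ factors through the group algebra of $(Y\otimes\Zl)/(q\tau-1)$. This group is $\bT^F_\ell$ for a maximal torus $\bT$, and it is killed by $N$ by Lemma \ref{l:tori}. Hence $\theta(J)=0$. As $R$ is finite over $Q_I$, we conclude that
\begin{equation}\label{e:radical}
J\cap Q_I\subseteq\sqrt{\fb_{I,w}} .
\end{equation}

The ring $R/J$ is finite over $\Zl$. By \eqref{e:radical}, the elements $\phi(y_i)-y_i$ together with $\ell$ form a system of parameters of the regular local ring $Q_I$. So they form a regular sequence, and $Q_I/\fb_{I,w}$ is finite and free over $\Zl$.

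It remains to show that its generic fibre is reduced, since the last assertion then follows from \eqref{e:radical}. Take $\theta$ with values in $\bQl$. The completed local ring of $R\otimes\bQl$ at $\theta$ is the completed symmetric algebra on the elements $\log(e^\lambda/\theta(e^\lambda))$. Both $\phi'$ and the stabilizer of $\theta$ in $W_I$ act linearly in these coordinates. The completed local ring of $Q_I\otimes\bQl$ is the ring of invariants of this stabilizer.

The eigenvalues of $\phi'$ in degree $j\geq1$ are $q^j$ times roots of unity, so they differ from $1$. Therefore $\phi-1$ is invertible on the cotangent space of $Q_I\otimes\bQl$ at $\theta$. So $\fb_{I,w}$ generates the maximal ideal at this point. \qed

\subsection{Proof of Lemma \ref{l:relative}}\label{ss:relative}
Put $K=Q\otimes_{\Zl}Q$. Let $K_1$ and $K_2$ denote $Q$, regarded as a $K$-algebra by $f\otimes g\mapsto fg$ and by $f\otimes g\mapsto f\psi(g)$ respectively. We first show that
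\begin{equation}\label{e:transverse}
K_1\otimes^{\mathrm L}_KK_2\cong Z .
\end{equation}

Let $Q_0=\Zl[y_1,\dots,y_r]\subset Q$, and put $Q'=Q\otimes_{Q_0}Q$. Since $Q$ is flat over $Q_0$, the Koszul complex over $K$ on the elements $y_i\otimes1-1\otimes y_i$ resolves $Q'$. So $Q'\otimes^{\mathrm L}_KK_2\cong Z$, by Lemma \ref{l:fixed}. The left side of \eqref{e:transverse} is therefore $Q\otimes^{\mathrm L}_{Q'}Z$.

Now $Z$ is a finite $Q_0$-module, complete for the ideal $(\ell,y_1,\dots,y_r)$. Hence $Q'\otimes^{\mathrm L}_QZ=Q\otimes_{Q_0}Z\cong Z$ as $Q'$-modules. It follows that
\[
Q\otimes^{\mathrm L}_{Q'}Z\cong Q\otimes^{\mathrm L}_{Q'}Q'\otimes^{\mathrm L}_QZ\cong Z,
\]
which proves \eqref{e:transverse}.

Let $\mathscr P=\sH_I\otimes_{\Zl}\sH_I^{\mathrm{rev}}$, which is a $K$-linear monoidal category. Its action on $\mathscr M_1=\sH_I$ factors through $\mathscr P\otimes_KK_1$. Its action on $\mathscr M_2=(\sH_I)_{w\psi}$ factors through $\mathscr P\otimes_KK_2$. Comparing the bar constructions over $K$ and over $Z$ term by term, and using \eqref{e:transverse}, we get
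\[
\mathscr M_1\otimes_{\mathscr P}\mathscr M_2\simeq(\mathscr M_1\otimes_{K_1}Z)\otimes_{\mathscr P\otimes_KZ}(\mathscr M_2\otimes_{K_2}Z).
\]
This is the required equivalence. It is natural in the triple $(\mathscr P,\mathscr M_1,\mathscr M_2)$, which gives the stated compatibilities. \qed

\subsection{Proof of Lemma \ref{l:linear}}\label{ss:linear}
Identify $\mathfrak a/\mathfrak a^2$ with $Y\otimes\Zl$ by $e^\lambda-1\mapsto\lambda$. It suffices to give a $W$-equivariant linear map $Y\otimes\Zl\to\mathfrak a$ whose composite with the projection is multiplication by a unit.

In the classical types, use the standard inner product and the standard vectors $\varepsilon_i$, and take
\[
\lambda\longmapsto\sum_{\mu\in O}(\mu,\lambda)(e^\mu-1).
\]
In type $A_{n-1}$, let $O\subset Y$ consist of the projections of the $\varepsilon_i$ to the sum-zero hyperplane. The coefficients lie in $\Zl$ because $\ell\nmid n$, and the composite is $1$. In types $B$, $C$ and $D$, let $O=\{\pm\varepsilon_i\}$. The composite is then $2$.

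In the exceptional types, take
\[
\lambda\longmapsto\sum_\alpha\langle\alpha,\lambda\rangle(e^{\alpha^\vee}-1),
\]
where $\alpha$ runs over all roots. The composite is a scalar by Schur's lemma. Taking traces shows that it equals $2h$, where $h\in\{6,12,18,30\}$ is the Coxeter number. This is a unit, since $\ell$ is good. \qed

\section{Recollections on categorical traces}\label{s:traces}

Categories here are presentable stable $\infty$-categories, and tensor products are derived. Let $K$ be a commutative noetherian ring. Let $\sH$ be a compactly generated $K$-linear monoidal category in which the unit is compact and compact objects have left and right duals. Let $\phi$ be a $K$-linear monoidal autoequivalence of $\sH$. Write $\sH_\phi$ for the regular bimodule with its right action twisted by $\phi$, and put
\[
\Tr_K(\sH,\phi)=\sH\otimes_{\sH\otimes_K\sH^{\mathrm{rev}}}\sH_\phi .
\]
There is a canonical functor $\tr\colon\sH\to\Tr_K(\sH,\phi)$, with natural isomorphisms $\tr(U\otimes X)\cong\tr(X\otimes\phi U)$.

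We use the following standard facts; see \cite{GHW,Zh} and the appendix of \cite{E3}. All but (T2) are immediate from the definition.

\begin{enumerate}
\item[(T1)] The formation of $\Tr_K(\sH,\phi)$ commutes with extension of the scalars $K$.

\item[(T2)] If $\BB$ is a compact generator of $\sH$, then $\tr\BB$ is a compact generator of $\Tr_K(\sH,\phi)$. The complex $\REnd(\tr\BB)$ is the Hochschild homology, over $K$, of $\REnd(\BB)$ with coefficients in
\[
\RHom(\BB\otimes\BB,\ \BB\otimes\phi\BB).
\]
Here the algebra acts through the first factor of the source and the second factor of the target.

Suppose that the algebra and the coefficients are perfect over $K$ and lie in degrees $\leq0$. Then the bar construction shows that $\REnd(\tr\BB)$ is represented by finite free $K$-modules in degrees $\leq0$. This applies in \S\ref{s:soergel}, where both are base changes of finite modules over the regular ring $Q$.

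\item[(T3)] A monoidal functor $\sH'\to\sH$, together with a functor of $\sH'$-bimodules $f\colon\sH'_{\phi'}\to\sH_\phi$, induces a functor $\Tr_K(\sH',\phi')\to\Tr_K(\sH,\phi)$. It sends $\tr X$ to $\tr f(X)$.

\item[(T4)] Suppose that $\sH$ is linear, as a monoidal category, over a commutative $K$-algebra $K'$, and that $\phi$ is semilinear over an automorphism $\phi$ of $K'$. Then $K'/(\phi(f)-f\mid f\in K')$ acts by natural endomorphisms of the identity functor of $\Tr_K(\sH,\phi)$.

\item[(T5)] There is an equivalence $\Tr_K(\sH^{\mathrm{rev}},\phi)\simeq\Tr_K(\sH,\phi^{-1})$, compatible with the functors $\tr$.
\end{enumerate}

\end{document}
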